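\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\title{Real Algebraic Hypersurfaces of Prescribed Type}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We prove that every smooth embedding of a compact real algebraic set
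into a euclidean space of larger dimension can be approximated by
biregular embeddings with Zariski closed image.
For nonsingular sets in codimension at least two this is a recent
theorem of Banecki, who left open the case of hypersurfaces.
Our proof covers all codimensions and allows singularities.
It follows that a closed hypersurface is a limit of nonsingular rational
algebraic hypersurfaces as soon as it has one rational model.
In $\RR^3$ this happens exactly for spheres and for tori,
however knotted.
\end{abstract}


\section{Introduction}

This paper is about the problem of approximating a closed submanifold
$M \subset \RR^n$ by nonsingular real algebraic subsets of $\RR^n$.
Seifert~\cite{seifert} showed that this can be done for hypersurfaces.
The general problem was taken up by Nash~\cite{nash},
and Tognoli~\cite{tognoli} proved that every closed manifold has an
\emph{algebraic model}, that is, a nonsingular real algebraic set
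diffeomorphic to it.
Akbulut and King~\cite{ak} obtained approximations in $\RR^{n+1}$,
and the question of the optimal ambient dimension has recently been
answered by Banecki~\cite{banecki}.
(For other ambient varieties, see~\cite{benoist}.)

A manifold has many algebraic models, and one may ask whether the
model can be chosen in advance.
Let us call a regular map $g : W \to \RR^n$ a \emph{biregular embedding}
if $g(W)$ is an algebraic set and $g$ is an isomorphism onto it.
The question is then whether every smooth embedding of a compact
nonsingular algebraic set $W$ in $\RR^n$ is a limit of biregular embeddings.
Banecki proves that the biregular type can indeed be prescribed
when $n \geq \dim W + 2$; see~\cite[Theorem~1.4]{banecki}.
He applies this to another problem considered by Nash, that of
approximating $M$ by \emph{rational} algebraic sets.
He also points out that his approach gives neither the theorem nor its
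consequences when
\[
   n = \dim W + 1 \ .
\]
Seifert's method is of no help here.
It approximates a defining function of $M$ by a polynomial, and so
it gives no control over the isomorphism type of the zero set.

We will show that the answer is affirmative for hypersurfaces as well.
The argument does not use the results of~\cite{banecki}, and it applies
in every positive codimension to every compact algebraic set, singular or not.
It also shows that, for nonsingular $W$, the image can be taken to be
the real locus of a nonsingular closed subvariety of $\CC^n$.

The difficulty lies in the complex points.
A polynomial map which embeds $W$ may send two conjugate points of the
complexification of $W$ to the same real point.
Such \emph{solitary points} belong to the Zariski closure of the image,
and in general they survive small changes of the coefficients.
We remove them by sending the whole double locus of the complexified
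map to infinity, by means of a transformation
\begin{equation}\label{eq:pole}
   (x,y) \longmapsto \Big( x, \, y + \frac{\eta}{P(x)} \Big) \ ,
   \qquad x \in \RR^{n-1} , \ y \in \RR \ .
\end{equation}
For this to work, the cylinder $P(x)=0$ must contain the double locus
and miss the image of $W$.
Usually there is no such cylinder: a solitary point may well lie in the
region bounded by the hypersurface.
Most of the paper goes into creating one.

The main result, Theorem~\ref{thm:main}, is stated in
Section~\ref{ss:embeddings}, and in~\ref{ss:double} we collect
the facts we need about double loci.
Section~\ref{sec:moving} contains the construction.
In~\ref{ss:separation} we produce polynomials which are small near a real
convex set, and almost real and large on a given family of finite sets
away from it.
We use these twice:
\begin{itemize}
\item[(a)]
in~\ref{ss:clearing}, to change the map so that its solitary points leave
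a large region around the image of $W$;
\item[(b)]
in~\ref{ss:shears}, to change the coordinates of $\RR^n$ so that the
projection of the entire complex double locus misses that of the image of $W$.
\end{itemize}
Moving sets by shears which are close to the identity on a convex set
is a familiar technique in several complex variables;
see for instance~\cite{rr}.
What we need in addition is control of imaginary parts.

In Section~\ref{sec:proof} we apply~(\ref{eq:pole}) and finish the proof.
A local antecedent of this last step is Jelonek's theorem~\cite{jelonek}
that a nonsingular complex variety is covered by Zariski open sets
isomorphic to closed affine hypersurfaces.
Here a single open set has to contain all the real points.

Section~\ref{sec:applications} gives applications.
The smallest euclidean space in which a compact algebraic set embeds
biregularly is the smallest one in which it embeds smoothly.
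Nash's problem on rational approximation reduces, in every codimension,
to the existence of an abstract rational model,
and for surfaces in $\RR^3$ this gives a complete answer.


\section{Embeddings and Solitary Points}
\label{sec:embeddings}

\subsection{Smooth and biregular embeddings}
\label{ss:embeddings}

Our terminology is that of~\cite{bcr}.
Throughout, $W \subset \RR^m$ is a nonempty compact algebraic set and
$I(W) \subset \RR[z_1,\ldots,z_m]$ is the ideal of all polynomials
vanishing on it.
We write
\[
   A = \RR[z_1,\ldots,z_m]/I(W) \ ,
\]
and we let $X \subset \CC^m$ be the Zariski closure of $W$.
Thus $X \cap \RR^m = W$, the coordinate ring of $X$ is $A \otimes \CC$,
the complex dimension of $X$ is $\dim W$, and every irreducible component
of $X$ meets $W$.
The Zariski tangent space at $w \in W$ is
\[
   T_wW = \{ v \in \RR^m \mid dq_w(v) = 0 \mbox{ for all } q \in I(W) \} \ .
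\]
If $W$ is nonsingular, then the singular set $\Sing X$ has no real points.

A polynomial is \emph{real} if its coefficients are.
We call a polynomial \emph{monic} in one of its variables if it has
positive degree in that variable and the leading coefficient is a
nonzero constant.
For a compact set $B \subset \RR^m$, the norm $\| u \|_{C^r(B)}$ is the
maximum over $B$ of the partial derivatives of $u$ of order at most $r$.

\begin{definition}
A smooth map $f : \RR^m \to \RR^n$ is a \textit{smooth embedding of $W$}
if it is injective on $W$ and $df_w$ is injective on $T_wW$ for every $w \in W$.
\end{definition}

When $W$ is nonsingular, these maps are just the smooth extensions of
embeddings of the manifold $W$.

\begin{definition}
A regular map $g : W \to \RR^n$ is a \textit{biregular embedding} if
$g(W)$ is an algebraic subset of $\RR^n$ and $g : W \to g(W)$ has a
regular inverse.
\end{definition}

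\begin{theorem}
\label{thm:main}
Let $W \subset \RR^m$ be a compact algebraic set, $B \subset \RR^m$ a closed
ball containing $W$, and $f : \RR^m \to \RR^n$ a smooth embedding of $W$,
where $n \geq 2$ and $n > \dim W$.
Then, for every $r \geq 1$ and $\e > 0$, there are a real polynomial $p$,
positive on $B$, and a map $g = (g_1,\ldots,g_n)$ with
$g_i \in \RR[z_1,\ldots,z_m,1/p]$, such that:
\begin{itemize}
\item[(a)]
$\| g - f \|_{C^r(B)} < \e$;
\item[(b)]
$g|_W$ is a biregular embedding;
\item[(c)]
$g$ maps $U = \{ z \in X \mid p(z) \neq 0 \}$ isomorphically onto the
Zariski closure $Y$ of $g(W)$ in $\CC^n$.
\end{itemize}
If $W$ is nonsingular, we can arrange that $Y$ is nonsingular.
\end{theorem}

The following example shows why it is not enough to approximate $f$ by
polynomials.

\begin{example}
\label{ex:limacon}
Let $W$ be the circle $a^2 + b^2 = 1$ and let
\[
   \varphi (a,b) = \big( (a+2)a, \, (a+2)b \big) \ .
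\]
This map embeds $W$ as the lima\c{c}on with polar equation
$\rho = 2 + \cos \theta$.
It also sends the two points $(-2, \pm i \sqrt 3)$ of $X$ to the origin,
which is therefore a solitary point of the Zariski closure
\[
   (x^2 + y^2 - x)^2 = 4 (x^2 + y^2) \ .
\]
The two conjugate branches at the origin are transverse.
After a small change in the coefficients of $\varphi$, they still meet in
a single nearby point, and this point is real.
Every line through it meets the image of $W$, so no transformation of the
form~(\ref{eq:pole}) which is regular on that image has a pole there.
\end{example}

\begin{lemma}
\label{lem:open}
Let $B$ be a closed ball containing $W$.
\begin{itemize}
\item[(a)]
The smooth embeddings of $W$ form an open set for the $C^1(B)$-norm.
\item[(b)]
If a real polynomial map $\varphi$ is a smooth embedding of $W$, then
there are $c, \delta > 0$ such that
\[
   | \im \varphi (z) | \geq c \, | \im z |
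   \qquad \mbox{for all } z \in X \mbox{ with } \dist (z,B) \leq \delta \ .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We pass to subsequences without comment.

(a) Suppose that maps $f_j$ which are not smooth embeddings of $W$
converge to one, $f$, which is.
Either $(df_j)_{w_j}$ kills a unit vector $v_j \in T_{w_j}W$,
or $f_j(w_j) = f_j(w_j')$ for distinct points $w_j, w_j' \in W$.
In the second case $w_j$ and $w_j'$ have the same limit, as $f|_W$ is
injective, and we let $v_j$ be the unit vector along $w_j - w_j'$.
In both cases $w_j \to w$ and $v_j \to v$, where $v$ is a unit vector in
$T_wW$ and $df_w(v) = 0$.
This is a contradiction.

(b) Otherwise there are nonreal points $z_j \in X$ with
$\dist (z_j,B) \to 0$ and $|\im \varphi (z_j)| / |\im z_j| \to 0$.
We may assume that $z_j \to w \in X \cap B = W$ and
$\im z_j / |\im z_j| \to v$.
For every real polynomial $q$,
\[
   \frac{\im q(z_j)}{|\im z_j|} \longrightarrow dq_w (v) \ .
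\]
Applied to the elements of $I(W)$ and to the components of $\varphi$,
this gives $v \in T_wW$ and $d\varphi_w(v) = 0$, again a contradiction.
\end{proof}

\subsection{The double locus}
\label{ss:double}

Recall that a polynomial map from a complex algebraic set to $\CC^k$ is
finite if and only if it is proper in the euclidean topology.
A finite map has finite fibers, and it takes algebraic subsets to
algebraic subsets of the same dimension.

Let $\varphi : \CC^m \to \CC^n$ be a real polynomial map whose restriction
to $X$ is finite, and let $R = \RR[v_1,\ldots,v_n]$.
The pullback $\varphi^* : R \to A$ makes $A$ a finitely generated $R$-module.

\begin{definition}
The \textit{double locus} $C(\varphi) \subset \CC^n$ is the zero set of the
annihilator of the $R$-module $A / \varphi^* R$.
\end{definition}

This algebraic set is invariant under conjugation.
It is contained in $\varphi (X)$, since the annihilator contains the kernel
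of $\varphi^*$.
If $\Phi$ is a real polynomial automorphism of $\CC^n$, then
$C(\Phi \circ \varphi) = \Phi (C(\varphi))$.

\begin{lemma}
\label{lem:double}
Let $\varphi$ be as above.
\begin{itemize}
\item[(a)]
If $P \in R$ vanishes on $C(\varphi)$ and $p = \varphi^* P$, then the
$\RR$-algebra $A[1/p]$ is generated by $1/p$ and the components of $\varphi$.
\item[(b)]
Let $w \in W$.
If $w$ is the only point of $X$ mapped to $\varphi (w)$, and $d\varphi_w$ is
injective on $T_wW$, then $\varphi (w) \notin C(\varphi)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By the Nullstellensatz, a power of $P$ annihilates $A/\varphi^*R$.

(b) Let $\fm \subset R$ be the maximal ideal of $\varphi (w)$.
The finite $\RR$-algebra $A / \fm A$ has $w$ as its only complex point,
so it is local with residue field $\RR$.
Its tangent space is the kernel of $d\varphi_w$ on $T_wW$, which is zero.
Hence $A / \fm A = \RR$.
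By Nakayama's lemma, $A/\varphi^*R$ vanishes after localization at $\fm$,
so its annihilator is not contained in $\fm$.
\end{proof}


\section{Moving the Double Locus}
\label{sec:moving}

\subsection{Separating polynomials}
\label{ss:separation}

Our modifications will all come from the next lemma.
The case $k=0$, in which $E$ is a finite set, is allowed.

\begin{lemma}
\label{lem:separation}
Let $B \subset \RR^m$ be a nonempty compact convex set and
$\tau : \CC^m \to \CC^k$ a real polynomial map.
Let $E \subset \CC^m$ be a compact set, invariant under conjugation,
such that $\tau (E) \subset \RR^k$ and $\tau|_E$ has finite fibers.
Given $\delta, \e, \Lambda > 0$ and $r \geq 1$, there is a real polynomial $u$
such that:
\begin{itemize}
\item[(a)]
$\| u \|_{C^r(B)} < \e$;
\item[(b)]
$|\im u(z)| < \e$ for all $z \in E$;
\item[(c)]
$\re u(z) > \Lambda$ for all $z \in E$ with $\dist (z,B) \geq \delta$;
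\item[(d)]
$|\im u(z)| \leq \e \, |\im z|$ for all $z \in E$ with
$\dist (z,B) \leq \delta /4$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $N$ and $N'$ be the closed neighborhoods of $B$ in $\CC^m$ of radii
$\delta/2$ and $\delta/4$.
They are compact, convex and invariant under conjugation.

We first treat one fiber.
For $s \in \tau (E)$, let $E_s = E \cap \tau^{-1}(s)$.
We claim that there is a real polynomial $q_s$ with
\[
   |q_s| < \tfrac 14 \ \mbox{ on } N \ , \qquad
   q_s = 1 \ \mbox{ on } E_s \smallsetminus N \ .
\]
For each point $a$ of the finite set $E_s \smallsetminus N$, convexity gives
a complex linear form $\lambda$ with $\re \lambda < \re \lambda (a)$ on $N$.
For a large real constant $\kappa$, the function
$\ell_a = (\lambda + \kappa)/(\lambda (a) + \kappa)$ has $\ell_a(a) = 1$ and
$|\ell_a| < 1$ on $N$.
Let $e_a$ be a polynomial equal to $1$ at $a$ and to $0$ at the other
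points of $E_s \smallsetminus N$.
For large $j$, the polynomial $q = \sum_a e_a \ell_a^j$ has the two required
properties.
Since $N$ and $E_s$ are invariant under conjugation, so does the real
polynomial $q_s(z) = \frac 12 \big( q(z) + \overline{q(\bar z)} \big)$.

The open set
\[
   O_s = \big\{ |q_s| < \tfrac 14 , \ \dist (\cdot,B) < \delta \big\}
   \cup \big\{ |q_s - 1| < \tfrac 14 \big\}
\]
contains $E_s$.
As $E$ is compact, $s$ has an open neighborhood $T_s$ in $\RR^k$ with
$E \cap \tau^{-1}(T_s) \subset O_s$.
Cover $\tau (E)$ by finitely many of these, $T_\alpha$, with corresponding
polynomials $q_\alpha$.
Choose smooth functions $\chi_\alpha \geq 0$ on $\RR^k$, supported in
$T_\alpha$, whose sum is $1$ on $\tau (E)$.

By Runge's theorem, there are polynomials $\theta_j$ in one variable which
converge uniformly to $0$ on the disc $|\zeta| \leq \frac 14$ and to $1$ on
the disc $|\zeta - 1| \leq \frac 14$.
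Symmetrizing as above, we take them to be real.
On $\tau^{-1}(\RR^k)$, a set which contains $E$ and $\RR^m$, define
\begin{equation}\label{eq:uj}
   u_j = (\Lambda + 1) \sum_\alpha (\chi_\alpha \circ \tau) \cdot
   (\theta_j \circ q_\alpha) \ .
\end{equation}
On $E$, the functions $u_j$ converge uniformly to a real-valued function,
which equals $\Lambda + 1$ wherever $\dist (z,B) \geq \delta$.
So $u_j$ satisfies (b) and (c) for large $j$.

The polynomials $\theta_j \circ q_\alpha$ converge uniformly to $0$ on $N$.
By Cauchy's estimates, each of their derivatives converges uniformly to $0$
on $N'$.
This gives (a) for large $j$.
If $z \in N'$, then the segment from $z$ to $\re z$ lies in $N'$, and
$\theta_j \circ q_\alpha$ is real at $\re z$.
Hence
\begin{equation}\label{eq:lipschitz}
   | \im \theta_j (q_\alpha (z)) | \leq c_j \, |\im z|
   \qquad \mbox{for } z \in N' \ ,
\end{equation}
with constants $c_j \to 0$.

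Fix $j$ so large that $u_j$ satisfies (a), (b) and (c), and
$2(\Lambda + 1) c_j \leq \e$.
Define $u$ by~(\ref{eq:uj}) with each $\chi_\alpha$ replaced by a real
polynomial $p_\alpha$ which is $C^r$-close to it on a cube containing
$\tau (E \cup B)$.
If the approximation is good enough, then (a), (b) and (c) persist, and
$\sum_\alpha |p_\alpha| \leq 2$ on $\tau (E)$.
Since $p_\alpha \circ \tau$ is real on $E$, property (d) follows
from~(\ref{eq:lipschitz}).
\end{proof}

\subsection{Clearing a half-cylinder}
\label{ss:clearing}

From now on $n \geq 2$.
We write points of $\CC^n$ as $(x,y)$, with $x \in \CC^{n-1}$ and
$y \in \CC$, and we set $\pr (x,y) = x$.
Let $D_\rho$ be the closed ball of radius $\rho$ about the origin in
$\RR^{n-1}$, and consider the two subsets of $\RR^n$
\[
   K = D_1 \times [-1,1] \ , \qquad
   \Omega = D_3 \times (-\infty, 2] \ .
\]

\begin{proposition}
\label{prop:clearing}
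Let $W$, $B$ and $f$ be as in Theorem~\ref{thm:main}, and suppose that $f(B)$
lies in the interior of $K$.
Then, for every $r \geq 1$, the map $f$ is a $C^r(B)$-limit of real
polynomial maps $\varphi = (\pi,h) : \CC^m \to \CC^{n-1} \times \CC$ such that:
\begin{itemize}
\item[(a)]
$\varphi$ is a smooth embedding of $W$ and $\varphi (B)$ lies in the
interior of $K$;
\item[(b)]
$\pi|_X$ is finite;
\item[(c)]
$X \cap \varphi^{-1}(\Omega) = W$.
\end{itemize}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:open}(a), property (a) holds for all maps close enough
to $f$.
We start from any polynomial approximation $(\pi,h)$ of $f$.

The projective closure of $X$ meets the hyperplane at infinity in a set of
dimension at most $n-2$.
So there are real linear forms $\ell_1,\ldots,\ell_{n-1}$ with no common zero
on that set, and then $\max_i |\ell_i(z)|$ is bounded below by a positive
multiple of $|z|$ for large $z \in X$.
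Replace each $\pi_i$ by $\pi_i + \eta \ell_i^N$, where $N > \deg \pi$ and
$\eta \neq 0$ is small.
Now $\pi|_X$ is proper, and (b) holds.

We obtain (c) by changing $h$ alone.
The set
\[
   E = X \cap \pi^{-1}(D_3)
\]
is compact and invariant under conjugation, and $\pi|_E$ has finite fibers.
Since $\pi$ is real on $E$, Lemma~\ref{lem:open}(b) gives $c, \delta > 0$ with
\begin{equation}\label{eq:imh}
   |\im h(z)| \geq c \, |\im z|
   \qquad \mbox{for } z \in E , \ \dist (z,B) \leq \delta \ .
\end{equation}
All real points of $X$ lie in $B$.
Hence, by~(\ref{eq:imh}) and compactness, there is $c' > 0$ such that
$|\im h| \geq c'$ at the points of $E$ with
$\delta/4 \leq \dist (z,B) \leq \delta$.

Apply Lemma~\ref{lem:separation} with $\tau = \pi$, with
$\Lambda = 2 + \max_E |h|$, and with an arbitrarily small $\e < \min (c,c')$.
Let $u$ be the resulting polynomial and let $z \in E$.
\begin{itemize}
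\item
If $\dist (z,B) \geq \delta$, then $\re (h+u)(z) > 2$.
\item
If $\delta/4 \leq \dist (z,B) \leq \delta$, then
$|\im (h+u)(z)| \geq c' - \e > 0$.
\item
If $\dist (z,B) \leq \delta/4$, then
$|\im (h+u)(z)| \geq (c - \e) \, |\im z|$.
\end{itemize}
So $(h+u)(z) \in (-\infty,2]$ only if $z$ is real, that is, $z \in W$.
For small $\e$ the map $\varphi = (\pi,h+u)$ still satisfies (a), so it sends
$W$ into $K \subset \Omega$.
This proves (c).
\end{proof}

\subsection{Two shears}
\label{ss:shears}

Proposition~\ref{prop:clearing} will keep the double locus away from $\Omega$.
The projection of the double locus to $\CC^{n-1}$ may nevertheless meet $D_1$,
because of real points lying high above $K$ and of points with $x$ real
and $y$ nonreal.
The next proposition moves both kinds of points.

\begin{proposition}
\label{prop:shears}
Let $F(x,y)$ be a real polynomial, monic in $y$.
Let $V \subset \{ F = 0 \} \subset \CC^n$ be an algebraic set of dimension
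at most $n-2$, invariant under conjugation and disjoint from $\Omega$.
Then, for every $r \geq 1$, there are real polynomial automorphisms $\Phi$ of
$\CC^n$, arbitrarily $C^r(K)$-close to the identity, such that:
\begin{itemize}
\item[(a)]
$\pr (\Phi (V)) \cap D_2 = \emptyset$;
\item[(b)]
$F \circ \Phi^{-1}$ is monic in $y$.
\end{itemize}
\end{proposition}

\begin{proof}
We may assume that $V \neq \emptyset$.
Since $\pr$ is finite on $\{ F = 0 \}$, the set $\pr (V)$ is algebraic of
dimension at most $n-2$.
It lies in the zero set of a nonconstant real polynomial $G(x)$.
Write $x = (t,s)$, with $t \in \CC^{n-2}$ and $s \in \CC$.
The statement is invariant under rotations of $\RR^{n-1}$, so we may assume
that the leading form of $G$ does not vanish on the $s$-axis.
Then $G$ is monic in $s$.

Let $T$ be the closed ball of radius $2$ about the origin in $\RR^{n-2}$
(a point if $n=2$).
The equations $G = F = 0$ show that
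\[
   E = V \cap \{ t \in T \}
\]
is compact and that $t$ has finite fibers on it.
Both shears below preserve $t$, so only the points of $E$ matter for (a).

The first shear is
\[
   \Phi_1 (t,s,y) = (t, \, s, \, y + \sigma (t,s)) \ , \qquad
   \sigma = \Big( \frac{t_1^2 + \ldots + t_{n-2}^2 + s^2}{4} \Big)^{N} .
\]
As $N \to \infty$, it converges to the identity in $C^r(K)$.
Consider a real point of $E$.
If $(t,s) \in D_3$, then $y > 2$, because $V$ misses $\Omega$, and
$\sigma \geq 0$.
If $(t,s) \notin D_3$, then $\sigma \geq (9/4)^N$.
As $y$ is bounded on $E$, for large $N$ we get:
\begin{equation}\label{eq:high}
   \mbox{every real point of } E_1 = \Phi_1(E) \mbox{ has } y > 2 \ .
\end{equation}
Moreover, if $2N > \deg F$, then
\[
   F_1 = F \circ \Phi_1^{-1} = F(t,s,y - \sigma)
\]
is monic in $s$.
Indeed, if $F$ has degree $e$ in $y$, then $(y - \sigma)^e$ is monic of degree
$2Ne$ in $s$, whereas the other terms have degree at most
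$\deg F + 2N(e-1)$ in $s$.
We fix a large $N$ with these properties.

For the second shear, choose $L \geq 2$ with $|s|, |y| \leq L$ on $E_1$,
and consider the convex set
\[
   B' = T \times [-L,2] \subset \RR^{n-1}
\]
in the space with coordinates $(t,y)$.
By~(\ref{eq:high}), a point of $E_1$ with $(t,y) \in B'$ has $\im s \neq 0$.
By compactness, there is $\delta > 0$ such that
\[
   |\im s| \geq \delta \quad
   \mbox{ at the points of } E_1 \mbox{ with }
   \dist ((t,y),B') \leq \delta \ .
\]
Apply Lemma~\ref{lem:separation} to $B'$, to the image of $E_1$ in
$(t,y)$-space and to $\tau (t,y) = t$, with $\Lambda = L + 2$ and with an
arbitrarily small $\e < \delta$.
We obtain a real polynomial $u(t,y)$ which is $C^r$-small on $B'$.
At a point of $E_1$ with $\dist ((t,y),B') \leq \delta$, the number $s + u$ is
not real.
At any other point of $E_1$, its real part is greater than $2$.
Thus $s + u$ maps the compact set $E_1$ into $\CC \smallsetminus [-2,2]$.

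The same is true of $s + \tilde u$, where
\[
   \tilde u = u + \eta \, y^{N'} \ ,
\]
$N'$ is a fixed integer greater than $\deg u$ and $\deg F_1$, and
$\eta \neq 0$ is small.
We set
\[
   \Phi_2 (t,s,y) = (t, \, s + \tilde u(t,y), \, y) \ , \qquad
   \Phi = \Phi_2 \circ \Phi_1 \ .
\]
Since $D_2 \subset T \times [-2,2]$, property (a) holds.
Since $F_1$ is monic in $s$, the polynomial
$F \circ \Phi^{-1} = F_1(t, s - \tilde u, y)$ is monic in $y$, by the same
count of degrees as before.
Finally, the points of $\Phi_1(K)$ have $(t,y) \in B'$.
So $\Phi$ is as $C^r(K)$-close to $\Phi_1$ as we wish, once $\e$ and $\eta$
are small.
\end{proof}


\section{Proof of the Embedding Theorem}
\label{sec:proof}

We now put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After rescaling $\RR^n$, we may assume that $f(B)$ lies in the interior of $K$.
Let $\varphi = (\pi,h)$ be an approximation of $f$ given by
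Proposition~\ref{prop:clearing}.
As $\pi|_X$ is finite, so is $\varphi|_X$, and $h$ is integral over the
subalgebra of $A$ generated by the components of $\pi$.
So there is a real polynomial $F(x,y)$, monic in $y$, which vanishes on
$\varphi (X)$.

Let $V = C(\varphi)$.
If $W$ is nonsingular, let instead $V = C(\varphi) \cup \varphi (\Sing X)$.
We check the hypotheses of Proposition~\ref{prop:shears}.
The set $V$ is algebraic, invariant under conjugation and contained in
$\varphi (X)$.
By Proposition~\ref{prop:clearing}(a) and~(c), any point of
$\varphi (X) \cap \Omega$ is of the form $\varphi (w)$ with $w \in W$, and $w$
is its only preimage in $X$.
By Lemma~\ref{lem:double}(b), such a point is not in $C(\varphi)$.
It is not in $\varphi (\Sing X)$ either, when $W$ is nonsingular.
Hence
\[
   V \cap \Omega = \emptyset \ .
\]
Every irreducible component of $\varphi (X)$ has dimension at most $n-1$ and
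contains a point of $\varphi (W) \subset \Omega$.
So $V$ contains none of these components, and $\dim V \leq n-2$.

Let $\Phi$ be given by Proposition~\ref{prop:shears}, so close to the identity
that $\psi = \Phi \circ \varphi$ is close to $f$ in $C^r(B)$ and
$\psi (B) \subset K$.
The polynomial $F' = F \circ \Phi^{-1}$ is monic in $y$ and vanishes on
$\psi (X)$.
Therefore $\pr (\Phi (V))$ is an algebraic subset of $\CC^{n-1}$.
It is invariant under conjugation and disjoint from $D_2$.
Let $P(x)$ be the sum of the squares of a finite set of real generators of
its ideal.
Then $P > 0$ on $D_2$, and $P \circ \pr$ vanishes on
$\Phi (V) \supset C(\psi)$.

Write $\psi = (\xi, \zeta)$, where $\xi$ consists of the first $n-1$
components.
The polynomial $p = P(\xi)$ is positive on $B$.
For a real number $\eta \neq 0$, define
\[
   g = (\xi, \zeta') \ , \qquad \zeta' = \zeta + \frac{\eta}{p} \ .
\]
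For small $\eta$, this map satisfies (a).

We claim that the components of $g$ generate the $\RR$-algebra $A[1/p]$.
By Lemma~\ref{lem:double}(a), this algebra is generated by $\xi$, $\zeta$ and
$1/p$.
Let $e$ be the degree of $F'$ in $y$, and scale $F'$ so that its leading
coefficient is $1$.
Expanding the relation $F'(\xi, \zeta' - \eta /p) = 0$, we find
\[
   \frac{(-\eta)^e}{p^e} + \sum_{j=1}^e \frac{b_j(\xi,\zeta')}{p^{e-j}} = 0
   \qquad \mbox{in } A[1/p] \ ,
\]
for some real polynomials $b_j$.
Multiplication by $p^{e-1}$ gives
\[
   \frac{(-\eta)^e}{p} = - \sum_{j=1}^e b_j(\xi,\zeta') \, P(\xi)^{j-1} \ .
\]
So $1/p$ is a polynomial in $\xi$ and $\zeta'$.
Then so is $\zeta = \zeta' - \eta/p$, and the claim follows.

The claim says that $g$ is a closed embedding, defined over $\RR$, of the
affine variety $U = \{ z \in X \mid p(z) \neq 0 \}$ into $\CC^n$.
Let $Y = g(U)$.
The set $W$ is contained in $U$ and Zariski dense in it, so $Y$ is the
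Zariski closure of $g(W)$.
This proves (c).

By the claim again, there is a real polynomial map $Q : \CC^n \to \CC^m$ with
$Q (g(z)) = z$ on $U$.
In particular, $g(z)$ is real only if $z$ is.
Hence $g(W) = Y \cap \RR^n$ is an algebraic set and $Q$ is a regular inverse
of $g|_W$.
This proves (b).

If $W$ is nonsingular, then $p$ vanishes on $\Sing X$ by our choice of $V$.
So $U$ is nonsingular, and so is $Y$.
\end{proof}

\begin{remark}
In general $U$ has to be smaller than $X$.
For instance, a nonsingular hypersurface of $\CC^n$ has trivial canonical
bundle, so $U = X$ is impossible in codimension one when $X$ is nonsingular
with nontrivial canonical bundle.
\end{remark}

\begin{remark}
The target $\RR^n$ is used in an essential way, since we send the solitary
points to infinity.
The closure of $g(W)$ in $\PP^n$ may have further real points on the
hyperplane at infinity.
We make no claim about biregular embeddings into $S^n$ or $\RR\PP^n$.
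\end{remark}


\section{Applications}
\label{sec:applications}

\subsection{Embedding dimension}

\begin{corollary}
\label{cor:dimension}
Let $W$ be a compact algebraic set, and let $n \geq 2$ and $n > \dim W$.
Then $W$ has a biregular embedding in $\RR^n$ if and only if it has a smooth
embedding in $\RR^n$.
\end{corollary}

\begin{proof}
One direction is Theorem~\ref{thm:main}.
Conversely, a biregular embedding is injective and induces isomorphisms of
Zariski tangent spaces onto those of its image.
It is given near $W$ by rational functions without poles, and a cutoff
function turns it into a smooth embedding of $W$.
\end{proof}

\begin{example}
Let $W$ be a compact nonsingular curve, of any genus, with $k$ connected
components.
Any arrangement of $k$ disjoint smooth ovals in the plane is a limit of
nonsingular algebraic curves biregularly isomorphic to $W$.
We may also prescribe which component goes to which oval.
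\end{example}

\begin{example}
A compact nonsingular algebraic surface is biregularly isomorphic to an
algebraic surface in $\RR^3$ if and only if it is orientable.
\end{example}

The statement about complex points in Theorem~\ref{thm:main} gives a
topological criterion for a projective variety to be an affine hypersurface
around its real locus.

\begin{corollary}
Let $Z$ be an irreducible nonsingular projective variety over $\RR$,
of dimension $d \geq 1$, with $Z(\RR) \neq \emptyset$.
The following are equivalent:
\begin{itemize}
\item[(a)]
the manifold $Z(\RR)$ embeds smoothly in $\RR^{d+1}$;
\item[(b)]
some Zariski open subset of $Z$ containing $Z(\RR)$ is isomorphic over $\RR$
to a closed hypersurface in affine $(d+1)$-space.
\end{itemize}
\end{corollary}

\begin{proof}
Clearly (b) implies (a).
For the converse, remove from $Z \subset \PP^N$ the quadric
$z_0^2 + \ldots + z_N^2 = 0$.
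What remains is an affine variety $X$ with $X(\RR) = Z(\RR)$.
Its real points are Zariski dense, since it is irreducible and has a
nonsingular real point.
Now apply Theorem~\ref{thm:main}(c).
\end{proof}

\subsection{Rational approximation}

An irreducible algebraic set of dimension $d$ is \emph{rational} if it is
birational over $\RR$ to $\RR^d$.
We say that a closed submanifold $M \subset \RR^n$ is \emph{approximated} by
algebraic sets of some kind if its inclusion is a $C^\infty$-limit of
embeddings whose images are nonsingular algebraic sets of that kind.
In codimension at least two, the next result is due to Banecki~\cite{banecki}.

\begin{corollary}
\label{cor:rational}
A closed submanifold $M \subset \RR^n$ of positive dimension is approximated
by rational algebraic sets if and only if it is diffeomorphic to a
nonsingular rational algebraic set.
\end{corollary}

\begin{proof}
The condition is clearly necessary.
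Conversely, let $f : W \to M$ be a diffeomorphism from a nonsingular rational
algebraic set.
Since $M$ is closed, $\dim M < n$.
By Theorem~\ref{thm:main}, $f$ is a $C^\infty$-limit of biregular embeddings
$g$.
The embeddings $g \circ f^{-1}$ converge to the inclusion of $M$, and their
images are nonsingular and rational because they are isomorphic to $W$.
\end{proof}

For surfaces, the rational models are known.
By Comessatti's theorem~\cite{comessatti} (see also~\cite{mangolte}),
a compact nonsingular rational real surface is connected and, if orientable,
is diffeomorphic to the sphere or to the torus.

\begin{corollary}
A closed surface in $\RR^3$ is approximated by rational algebraic surfaces if
and only if it is diffeomorphic to $S^2$ or to $S^1 \times S^1$.
\end{corollary}

\begin{proof}
Closed surfaces in $\RR^3$ are orientable, and the standard sphere and the
product of two standard circles are rational.
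The result follows from Comessatti's theorem and
Corollary~\ref{cor:rational}.
\end{proof}

\begin{example}
The boundary of a tubular neighborhood of any knot in $\RR^3$ is a limit of
nonsingular algebraic surfaces, each of which is biregularly isomorphic to
the product of two standard circles.
\end{example}


\end{document}
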